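\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{teo}{Theorem}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}

\newcommand{\Rd}{{\mathbb R}^2}
\newcommand{\C}{{\mathbb C}}
\newcommand{\ep}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\test}{{\mathcal C}_0^\infty}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Comparability of capacities without a $T(b)$ theorem]
{Analytic capacity and the kernels $x_i^{2n-1}/|x|^{2n}$,
without a $T(b)$ theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chousionis, Mateu, Prat and Tolsa proved that the capacity of the planar kernel
$(x_1^{2n-1},x_2^{2n-1})/|x|^{2n}$ is comparable to analytic capacity. We give a
short, self-contained proof. It uses no $T(1)$ or $T(b)$ theorem, and it does
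not assume Tolsa's theorem $\gamma\approx\gamma_+$, which is obtained along the
way. The main point is an inequality between mass, total variation and capacity
that improves itself.
\end{abstract}
\maketitle

Let $E\subset\C$ be compact. Its analytic capacity $\gamma(E)$ is the supremum of
$|f'(\infty)|$ over the functions $f$ that are analytic and bounded by $1$ outside
$E$. Equivalently, passing from $f$ to $T=\overline\partial f/\pi$,
\begin{equation}\label{acap}
\gamma(E)=\sup\Big\{|\langle T,1\rangle|:\ \supp T\subset E,\
\Big\|\frac1z*T\Big\|_\infty\le1\Big\},
\end{equation}
where $T$ ranges over complex distributions. If only positive measures are
admitted, one obtains the capacity $\gamma_+$. Tolsa \cite{semiad} solved
Painlev\'e's problem by showing that $\gamma$ and $\gamma_+$ are comparable.

For an integer $n\ge1$ and $x=(x_1,x_2)\in\Rd$, put
$$K_1(x)=x_1^{2n-1}/|x|^{2n},\qquad K_2(x)=x_2^{2n-1}/|x|^{2n}.$$
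Chousionis, Mateu, Prat and Tolsa discovered in \cite{cmpt1} that these kernels,
like the Cauchy kernel, become non-negative when they are symmetrized. In
\cite{cmpt2} they defined $\gamma_n(E)$ as the supremum of $|\langle T,1\rangle|$
over the real distributions $T$ supported on $E$ with $\|K_i*T\|_\infty\le1$ for
$i=1,2$. Their main result is the following.

\begin{teo}[\cite{cmpt2}]\label{main}
For each $n\ge1$ there is a constant $C=C(n)$ such that every compact set
$E\subset\Rd$ satisfies
$$C^{-1}\gamma_n(E)\le\gamma(E)\le C\gamma_n(E).$$
\end{teo}

The proof in \cite{cmpt2} uses Tolsa's theorem, as well as the $T(1)$ theorem and
the weak $(1,1)$ estimate for non-doubling measures. In addition, the proof of
Tolsa's theorem has to be repeated for the new kernels, with its induction on
scales and its use of the $T(b)$ theorem of Nazarov, Treil and Volberg \cite{ntv}
(see \cite{fv} for a recent account of that theorem). The same scheme is followed
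for related capacities in \cite{mpv} and \cite{cp}. A recent preprint of Sarkar
\cite{sarkar} obtains the subadditivity of $\gamma$ by function theory, but it
concerns analytic capacity alone.

Here we prove Theorem \ref{main} without any of these results. Besides elementary
Fourier analysis, we need only Whitney squares, the weak type of the centered
maximal function, and the theorems of Hahn--Banach and Brouwer. We compare all
the capacities with one that does not depend on $n$. Let $h(x,y,z)$ be the
distance from $x$ to the line through $y$ and $z$ (the horizontal one if $y=z$).
For a positive measure $\mu$ and $r>0$, set
\begin{equation}\label{defu}
u_\mu(x,r)=\iint\frac{h(x,y,z)^2+r^2}{(|x-y|^2+r^2)(|x-z|^2+r^2)}
\,d\mu(y)\,d\mu(z),
\end{equation}
and $U_\mu(x)=\sup_{r>0}u_\mu(x,r)$. For a bounded set $E$, let
$$\kappa(E)=\inf\{\|\sigma\|:\ \sigma\ge0,\ U_\sigma>1\text{ on }E\}.$$
Throughout, measures are finite and compactly supported, and $\|\cdot\|$ denotes
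total variation.

We combine the two kernels into $K=K_1-iK_2$, which equals $1/z$ when $n=1$. Let
$\gamma_{n,\C}$ be defined by \eqref{acap} with $K$ in place of $1/z$, and let
$\gamma_{n,+}$ be its version for positive measures.

\begin{teo}\label{kappa}
For each $n\ge1$ there is a constant $C=C(n)$ such that every compact set
$E\subset\Rd$ satisfies
$$C^{-1}\gamma_{n,\C}(E)\le\kappa(E)\le C\gamma_{n,+}(E).$$
\end{teo}

Since $\gamma_{n,+}\le\gamma_n\le\sqrt2\,\gamma_{n,\C}$, Theorem \ref{kappa} makes
all three capacities comparable to $\kappa$, for every $n$. As
$\gamma=\gamma_{1,\C}$, this proves Theorem \ref{main}, and Tolsa's theorem too.

The new ingredient is the way in which the $T(b)$ theorem is avoided. We first
treat measures that are almost positive, for which symmetrization is enough. The
resulting inequality contains an unwanted multiple of the total variation, and we
remove it by applying the inequality to itself.

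Several other ideas are borrowed. Symmetrization is due to Melnikov \cite{me} and
to Melnikov and Verdera \cite{mv}. The function $U_\mu^{1/2}$ is a regularized
form of Verdera's potential \cite{verdera}, and $\kappa$ is modelled on Tolsa's
dual description of $\gamma_+$ in \cite{indiana}. Smoothing at an intermediate
scale comes from \cite{mtv} and \cite{semiad}, and localization from Vitushkin
\cite{vi}. Truncation at a Lipschitz scale is a crude form of the suppressed
kernels of \cite{ntv}. Lemmas \ref{perm}, \ref{fourier} and \ref{local} are
versions of Lemmas 6, 7, 12 and 14 and of the growth estimate in \cite{cmpt2}; we
give shorter proofs of them.

Section \ref{secprelim} contains two preliminary lemmas and reduces Theorem
\ref{kappa} to three propositions. Section \ref{secsym} deals with symmetrization
and Section \ref{seclocal} with localization. The propositions are proved in
Sections \ref{secupper} and \ref{seclower}, and Section \ref{secremarks} collects
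some remarks.

\section{Preliminaries}\label{secprelim}

We fix $n$. The letter $C$ denotes constants depending only on $n$, and
$a\approx b$ means $C^{-1}a\le b\le Ca$. Discs $B(x,r)$ and squares are closed.
Functions in $\test$ are complex valued unless otherwise stated, and we identify
$\nu\in\test$ with the measure $\nu(x)\,dx$. Dilations of a mollifier are written
$\psi_r(x)=r^{-2}\psi(x/r)$.

\subsection{A mean value property}

The kernel $K$ is polyharmonic away from the origin. We use this in the following
form.

\begin{lemma}\label{mean}
For each $\eta>0$ there is a real function $\chi\in\test$, supported on $B(0,1)$,
such that $\int\chi=1$, $\|\chi\|\le1+\eta$ and $\chi*K=K$ outside $B(0,1)$.
\end{lemma}

\begin{proof}
By the binomial formula, $K$ is a linear combination of the functions
$\bar z^j/z^{j+1}$, $0\le j<n$, and their conjugates. Expanding
$(\bar z+\bar w)^j(z+w)^{-j-1}$ in powers of $w$ and $\bar w$, we see that the
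mean of $K(z+w)$ over the circle $|w|=r<|z|$ is a polynomial in $r^2$ of degree
less than $n$, with constant term $K(z)$. So the last property holds whenever
$\chi$ is radial, $\int\chi=1$ and $\int|x|^{2j}\chi=0$ for $1\le j<n$.

By linear independence, there are real radial test functions $\psi^{(l)}$ on
$B(0,1)$ with $\int|x|^{2j}\psi^{(l)}=\delta_{jl}$ for $0\le j,l<n$. Let
$\psi\ge0$ be a radial test function on $B(0,1)$ with integral $1$, and put
$$\chi=\psi_\ep-\sum_{l=1}^{n-1}\Big(\int|x|^{2l}\psi_\ep\Big)\psi^{(l)}.$$
This function has the required moments, and $\|\chi\|\le1+O(\ep^2)$ as $\ep\to0$.
\end{proof}

From now on $\chi$ denotes a fixed function of this kind, with $\eta=1$. By
homogeneity, $\chi_r*K=K$ outside $B(0,r)$, and $|\chi_r*K|\le C/r$ everywhere.

\subsection{Some properties of the potential}

For a complex measure $\nu$, set
$$\theta_\nu(x,r)=\int\frac{r}{|x-y|^2+r^2}\,d\nu(y).$$
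If $\mu$ is positive, then
\begin{gather}
u_\mu(x',r)\le(1+|x-x'|/r)^6\,u_\mu(x,r),\label{harnack}\\
\theta_\mu(x,r)^2\le u_\mu(x,r)\le u_\mu(x,s)+\theta_\mu(x,r)^2
\quad\text{for }0<s\le r,\label{monot}\\
u_\mu(x,r)\le\|\mu\|^2/\big(\dist(x,\supp\mu)^2+r^2\big).\label{decay}
\end{gather}
Indeed, each of the three factors in \eqref{defu} is the square of a
$1$-Lipschitz function of $x$ that is at least $r$. This gives \eqref{harnack}.
The difference $u_\mu-\theta_\mu^2$ is non-negative and non-increasing in $r$,
which gives \eqref{monot}. Finally, \eqref{decay} follows from
$h(x,y,z)\le\min(|x-y|,|x-z|)$.

The function $u_\mu$ is continuous, and it is increasing and quadratic in $\mu$.
Hence, for $\lambda>0$, the set $\{U_\mu>\lambda^2\}$ is open and bounded, and
\begin{equation}\label{weak}
\kappa(\{U_\mu>\lambda^2\})\le\|\mu\|/\lambda.
\end{equation}
The next lemma is the analogue for $\kappa$ of
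\cite[Lemma 5.1(a),(b)]{semiad}.

\begin{lemma}\label{cover}
Let $\sigma\ge0$ satisfy $U_\sigma>1$ on a compact set $E$. There are finitely
many squares $Q_j$, with side lengths $\ell_j$, such that each point lies in at
most $C$ of the squares $4Q_j$ and
$$\kappa\Big(\bigcup_j4Q_j\Big)\le C\|\sigma\|,\qquad
\sum_j\kappa(E\cap2Q_j)\le C\|\sigma\|.$$
Moreover, there are smooth functions $\vphi_j\ge0$, supported on $2Q_j$, with
$\sum_j\vphi_j=1$ on $E$ and $|\nabla^m\vphi_j|\le C\ell_j^{-m}$ for $m\le2$.
\end{lemma}

\begin{proof}
Let $\Omega=\{U_\sigma>\ep\}$, where $\ep<1$ is an absolute constant to be
chosen. Consider the maximal dyadic squares $Q_j$ with $10Q_j\subset\Omega$. On
$4Q_j$ the distance to $\Omega^c$ is comparable to $\ell_j$. So the squares $4Q_j$
have bounded overlap, and there is the usual Whitney partition of unity
$\{\vphi_j\}$ on $\Omega$. We keep only the finitely many $j$ for which $2Q_j$
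meets $E$. The first estimate follows from \eqref{weak}.

Let $x\in2Q_j$. For $r\ge\ell_j$, \eqref{harnack} applied with a nearest point of
$\Omega^c$ gives $u_\sigma(x,r)\le C\ep$. For $r<\ell_j$ and $z\notin4Q_j$, write
the integrand in \eqref{defu} as
$$\frac{h^2+r^2}{|x-y|^2+r^2}\cdot\frac1{|x-z|^2+r^2}.$$
The first factor is non-decreasing in $r$, and $|x-z|\ge\ell_j$. So the product is
at most twice its value at $r=\ell_j$. The same holds if $y\notin4Q_j$. Thus these
pairs $(y,z)$ contribute at most $2u_\sigma(x,\ell_j)\le C\ep$, and
$$U_\sigma\le U_{\sigma|4Q_j}+C\ep\quad\text{on }2Q_j.$$
Choose $\ep$ with $C\ep\le3/4$. Then $U_{\sigma|4Q_j}>1/4$ on $E\cap2Q_j$, so
$\kappa(E\cap2Q_j)\le2\sigma(4Q_j)$ by \eqref{weak}. Now sum over $j$.
\end{proof}

\subsection{Scheme of the proof of Theorem \ref{kappa}}

For $t>0$, let $A(t)$ be the least non-negative constant such that
\begin{equation}\label{defA}
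\Big|\int\nu\Big|\le t\,\|\nu\|+A(t)\,\kappa(\supp\nu)\,\|K*\nu\|_\infty
\qquad\text{for all }\nu\in\test,
\end{equation}
with $A(t)=\infty$ if there is none. The function $A$ is non-increasing. We shall
prove three statements.

\begin{prop}\label{start}
There is $q\in(0,1)$, depending only on $n$, such that $A(q)<\infty$.
\end{prop}

\begin{prop}\label{improve}
For each $\eta>0$ there is $C_\eta=C(n,\eta)$ such that
$$A\big((1+\eta)st\big)\le C_\eta\big(A(s)+sA(t)\big)\qquad\text{for all }s,t>0.$$
\end{prop}

\begin{prop}\label{lower}
Every compact set $E$ satisfies $\kappa(E)\le C\gamma_{n,+}(E)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{kappa}, given the propositions]
Only the inequality $\gamma_{n,\C}\le C\kappa$ remains. Fix $\eta$ with
$(1+\eta)q<1$. Starting from $t=q$ and applying Proposition \ref{improve}
repeatedly with $s=q$, we find that $A(t)<\infty$ for every $t>0$. Next fix $s$ so
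small that $(1+\eta)s\le1$ and $C_\eta s\le1/2$. Then
$$A(t)\le A\big((1+\eta)st\big)\le C_\eta A(s)+\tfrac12A(t),$$
and so $A(t)\le2C_\eta A(s)$ for every $t>0$. Letting $t\to0$ in \eqref{defA}, we
get
$$\Big|\int\nu\Big|\le C\,\kappa(\supp\nu)\,\|K*\nu\|_\infty,\qquad\nu\in\test.$$
Now let $T$ be supported on $E$ with $\|K*T\|_\infty\le1$, and let $U_\sigma>1$ on
$E$. Take $\nu=\psi_\ep*T$, where $\psi\ge0$ is a test function with integral $1$.
For small $\ep$, the support of $\nu$ lies in the open set $\{U_\sigma>1\}$. Hence
$|\langle T,1\rangle|=|\int\nu|\le C\|\sigma\|$, and we take the infimum over
$\sigma$.
\end{proof}

\section{Symmetrization and $L^2$ estimates}\label{secsym}

For distinct points $x,y,z$, put
\begin{align*}
p(x,y,z)=\re\big[K(x-y)\overline{K(x-z)}&+K(y-z)\overline{K(y-x)}\\
&+K(z-x)\overline{K(z-y)}\big].
\end{align*}
This is a symmetric function. It equals $p_1+p_2$, where $p_i$ is the same
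expression formed with $K_i$. The next lemma says that $p$ is comparable to the
square of Menger curvature.

\begin{lemma}\label{perm}
For distinct points $x,y,z$,
$$p(x,y,z)\approx\frac{h(x,y,z)^2}{|x-y|^2|x-z|^2}.$$
\end{lemma}

\begin{proof}
By continuity, we may assume that the triangle is non-degenerate and has no side
parallel to an axis. Write the vectors $x-y$, $y-z$, $z-x$ as $(t_j,t_js_j)$,
$j=1,2,3$, numbered so that $|s_1|\le|s_2|\le|s_3|$. The slopes $s_j$ are
distinct, and $\sum t_j=\sum t_js_j=0$. With $f(s)=(1+s^2)^n$ we have
$K_1(t,ts)=1/(tf(s))$. Since $K_1$ is odd,
$$p_1=-\frac{\sum_jt_jf(s_j)}{\prod_jt_jf(s_j)}.$$
The numerator would vanish if $f$ were affine. By Newton's interpolation formula
it therefore equals $t_3(s_3-s_1)(s_3-s_2)f[s_1,s_2,s_3]$, where the last factor
is the second divided difference of $f$. Moreover,
$$t_2t_3(s_3-s_2)=t_3t_1(s_1-s_3)=\pm|y-z|\,h(x,y,z),$$
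this being twice the signed area of the triangle. The squared side lengths are
$t_j^2(1+s_j^2)$, so
\begin{equation}\label{p1}
p_1=\frac{h(x,y,z)^2}{|x-y|^2|x-z|^2}\cdot
\frac{f[s_1,s_2,s_3]}{\prod_j(1+s_j^2)^{n-1}}.
\end{equation}
By the Hermite--Genocchi formula, $2f[s_1,s_2,s_3]$ is the mean of
$f''(\sum\lambda_js_j)$ over the simplex $\lambda_j\ge0$, $\sum\lambda_j=1$. We
have $f''(s)\approx(1+s^2)^{n-1}$. Also, $|\sum\lambda_js_j|$ is always at most
$|s_3|$, and it is at least $|s_3|/2$ when $\lambda_3\ge3/4$. Hence
$f[s_1,s_2,s_3]\approx(1+s_3^2)^{n-1}$, and the last factor in \eqref{p1} is
comparable to $[(1+s_1^2)(1+s_2^2)]^{1-n}$.

This factor is therefore positive and bounded, and it is comparable to $1$ if two
of the slopes have modulus at most $1$. The same holds for $p_2$, with the slopes
$1/s_j$. At least one of these two cases occurs.
\end{proof}

We now truncate $K$ at the scale where the potential reaches $1$. Given a positive
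measure $\mu$ and $r_0>0$, define
\begin{equation}\label{rho}
\rho(x)=\sup\big(\{r_0\}\cup\{r-|x-y|:\ y\in\Rd,\ r>0,\ u_\mu(y,r)>1\}\big).
\end{equation}
This function is finite by \eqref{decay}, and it is $1$-Lipschitz. Write
$u(x)=u_\mu(x,\rho(x))$ and $\theta(x)=\theta_\mu(x,\rho(x))$. Since
$u_\mu(x,r)\le1$ for $r>\rho(x)$, we have
$$\theta(x)^2\le u(x)\le1\qquad\text{for all }x.$$
Write $x\sim y$ if $|x-y|\le\min(\rho(x),\rho(y))$. By the Lipschitz condition,
\begin{equation}\label{far}
x\not\sim y\quad\Longrightarrow\quad|x-y|>\rho(x)/2.
\end{equation}
Set $k(x,y)=K(x-y)$ if $x\not\sim y$, and $k(x,y)=0$ otherwise. Finally, let
$$Sb(x)=\int k(x,y)\,b(y)\,d\mu(y).$$
The norms $\|\cdot\|_1$ and $\|\cdot\|_2$ are taken with respect to $\mu$.

\begin{lemma}\label{stop}
Let $b$ be a complex Borel function with $|b|\le1$. Then, with constants
independent of $\mu$ and $r_0$,
\begin{enumerate}
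\item[(a)] $|Sb(x)-(\chi_{\rho(x)}*K*(b\mu))(x)|\le C\theta(x)$ for every $x$;
\item[(b)] $\|Sb\|_2^2\le C\|\mu\|$;
\item[(c)] $\|u\|_1\le C\big(\|\mu\|^{1/2}\|Sb\|_2+\|1-b\|_1+\|\theta\|_2^2\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernels $k(x,y)$ and $(\chi_{\rho(x)}*K)(x-y)$ agree for $|x-y|>\rho(x)$, and
both are bounded by $C/\rho(x)$. Since $\mu(B(x,\rho(x)))\le2\rho(x)\theta(x)$,
(a) follows.

Let $\widetilde p$ be defined like $p$, with $k$ in place of $K$. Let $P=p$ on the
triples in which no two points are related by $\sim$, and let $P=0$ on the other
triples. Both functions are symmetric and bounded, and $P\ge0$. Multiple integrals
below are taken with respect to $\mu$ in each variable. By Lemma \ref{perm} and
\eqref{far},
\begin{equation}\label{rows}
\iint P(x,y,z)\,d\mu(y)\,d\mu(z)\le Cu(x)\le C\qquad\text{for all }x.
\end{equation}
Integrating first in $z$ and $x$, and using \eqref{far} again, we get
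$$N:=\iiint_{y\sim z,\ x\not\sim y}\frac1{|x-y|^2}
\le\int2\rho(y)\theta(y)\,\frac{5\theta(y)}{\rho(y)}\,d\mu(y)=10\|\theta\|_2^2.$$
The functions $\widetilde p$ and $P$ differ only when exactly one pair is related,
say $y\sim z$. In that case $|\widetilde p|\le C(|x-y|^{-2}+|x-z|^{-2})$. Hence
\begin{equation}\label{error}
\iiint|\widetilde p-P|\le CN\le C\|\theta\|_2^2.
\end{equation}
In particular, $\iiint|\widetilde p|\le C\|\mu\|$.

To prove (b) we may assume that $b$ is real. By Fubini's theorem,
$$\|Sb\|_2^2+2\re\int b\,Sb\,\overline{S1}\,d\mu
=\iiint\widetilde p(x,y,z)\,b(y)b(z)\le C\|\mu\|.$$
Taking $b=1$ gives $\|S1\|_2^2\le C\|\mu\|$. For general $b$ we then have
$\|Sb\|_2^2\le C\|\mu\|+C\|\mu\|^{1/2}\|Sb\|_2$, which gives (b).

For (c), consider the integrand in \eqref{defu} with $r=\rho(x)$. If $x\sim y$ or
$x\sim z$, then $h\le r$. Otherwise the term containing $h^2$ is at most $CP$ when
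$y\not\sim z$, by Lemma \ref{perm}, and at most $|x-y|^{-2}$ when $y\sim z$.
Therefore
$$\|u\|_1\le2\|\theta\|_2^2+N+C\iiint P.$$
Since $|1-b(x)b(y)b(z)|\le|1-b(x)|+|1-b(y)|+|1-b(z)|$, estimates \eqref{rows} and
\eqref{error} give
$$\iiint P\le\Big|\iiint\widetilde p(x,y,z)\,b(x)b(y)b(z)\Big|
+C\|1-b\|_1+C\|\theta\|_2^2.$$
The triple integral on the right equals $3\int b\,Sb\,\overline{S\bar b}\,d\mu$.
By (b), applied to $\bar b$, its modulus is at most $C\|\mu\|^{1/2}\|Sb\|_2$.
\end{proof}

\section{Growth and localization}\label{seclocal}

\begin{lemma}\label{fourier}
The Fourier transform $\widehat K$ is a homogeneous function of degree $-1$ which
is smooth and has no zeros on $\Rd\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $\xi=|\xi|(\cos\alpha,\sin\alpha)$ and $\ep>0$. Using polar coordinates, and
then the symmetry $t\mapsto t+\pi$, we have
\begin{align*}
\int K_1(x)e^{-\ep|x|-ix\cdot\xi}\,dx
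&=\int_{-\pi}^{\pi}\frac{\cos^{2n-1}(\alpha+t)}{\ep+i|\xi|\cos t}\,dt\\
&=-i\int_{-\pi}^{\pi}
\frac{|\xi|\cos t\,\cos^{2n-1}(\alpha+t)}{\ep^2+|\xi|^2\cos^2t}\,dt.
\end{align*}
Expand $(\cos\alpha\cos t-\sin\alpha\sin t)^{2n-1}$. The terms with an odd power
of $\sin t$ integrate to zero, and each of the others contains a factor $\cos t$.
So the integral is bounded by $C/|\xi|$, uniformly in $\ep$. Letting $\ep\to0$,
dominated convergence gives
$$\widehat{K_1}(\xi)=-\frac{i\cos\alpha}{|\xi|}
\sum_{m=0}^{n-1}a_m\cos^{2n-2-2m}\alpha\,\sin^{2m}\alpha,$$
where $a_m=\binom{2n-1}{2m}\int_{-\pi}^{\pi}\cos^{2n-2-2m}t\,\sin^{2m}t\,dt>0$.
Thus $\widehat{K_1}$ is purely imaginary and vanishes only where $\xi_1=0$.
Likewise, $i\widehat{K_2}$ is real and vanishes only where $\xi_2=0$.
\end{proof}

A \emph{bump} on $B(x,r)$ is a function $\vphi\in\test$ supported on that disc and
such that $|\nabla^m\vphi|\le r^{-m}$ for $m=0,1,2$.

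\begin{lemma}\label{local}
Let $\nu\in\test$ satisfy $\|K*\nu\|_\infty\le1$. For every disc $B(x_0,r)$ and
every bump $\vphi$ on it,
$$\text{\rm(a)}\ \ \Big|\int\vphi\nu\Big|\le Cr,\qquad
\text{\rm(b)}\ \ |\theta_\nu(x_0,r)|\le C,\qquad
\text{\rm(c)}\ \ \|K*(\vphi\nu)\|_\infty\le C.$$
\end{lemma}

\begin{proof}
Replacing $\nu(y)$ by $r\nu(x_0+ry)$, it suffices to prove each statement for the
disc $B(0,1)$.

(a) Let $t$ run through the integer powers of $2$, and take
$\beta\in\test(\Rd\setminus\{0\})$ with $\sum_t\beta(t\xi)=1$ for $\xi\ne0$. By
Lemma \ref{fourier}, there is a Schwartz function $\psi$ with
$\widehat\psi=\beta/\widehat K$. Then
$$\nu=\sum_tt^{-1}\,\psi_t*(K*\nu)\qquad\text{in }L^2(\Rd).$$
Since $\psi$ is the Laplacian of a Schwartz function, the $L^1(\Rd)$ norm of the
convolution of $\psi_t$ with the bump $\vphi(-\,\cdot\,)$ is at most
$C\min(1,t^2)$. Hence $|\int\vphi\nu|\le C\sum_t\min(t^{-1},t)\le C$.

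(b) A dyadic partition of unity gives
$(1+|y|^2)^{-1}=C\sum_{j\ge0}4^{-j}\phi_j(y)$, where $\phi_j$ is a bump on
$B(0,2^j)$. Apply (a) to each term.

(c) Fix $x\in\Rd$ and put $L=K-\chi*K$, which is supported on $B(0,1)$. We
integrate against $\nu(y)\,dy$ the three terms of
$$\vphi(y)K(x-y)=\vphi(x)L(x-y)+\vphi(y)(\chi*K)(x-y)+(\vphi(y)-\vphi(x))L(x-y).$$
The first contributes at most $\|L*\nu\|_\infty\le1+\|\chi\|$. The second is $C$
times a bump on $B(0,1)$, so (a) applies. The third is supported on $B(x,1)$, and
its $y$-derivatives of order $m\le2$ are bounded by $C|x-y|^{-m}$. Cutting it into
dyadic annuli about $x$, we write it as $C\sum_{j\ge0}\phi_j$, where now $\phi_j$
is a bump on $B(x,2^{-j})$. By (a), it contributes at most $C\sum_j2^{-j}$.
\end{proof}

\section{Proof of Propositions \ref{start} and \ref{improve}}\label{secupper}

In both proofs $\nu\in\test$ is non-zero, $E=\supp\nu$, and $\sigma$ is any
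positive measure with $U_\sigma>1$ on $E$. It suffices to prove \eqref{defA} with
$\|\sigma\|$ in place of $\kappa(E)$. We are free to multiply $\nu$ by a non-zero
complex number, and $\|K*\nu\|_\infty>0$ by Lemma \ref{fourier}.

\begin{proof}[Proof of Proposition \ref{start}]
Normalize $\nu$ so that $\int\nu\ge0$ and $\|K*\nu\|_\infty=\ep$, where
$\ep=\ep(n)<1$ will be chosen small. The constants below do not depend on $\ep$.
Put
$$\mu=|\nu|+\sigma,\qquad\nu=b\mu\ \text{ with }|b|\le1,\qquad
m=\|\mu-\nu\|=\|1-b\|_1.$$
We shall show that $\nu$ cannot be close to $\mu$, in the sense that
\begin{equation}\label{claim}
\|\mu\|\le Cm.
\end{equation}

First we discard the points of high density. By Lemma \ref{local}(b),
$|\theta_\nu|\le C_0\ep$ for some $C_0=C_0(n)$. Let $H$ be the set of points $x$
such that $\theta_\mu(x,r)>2C_0\ep$ for some $r$. For such $x$ and $r$ we have
$\theta_{|\mu-\nu|}(x,r)>\theta_\mu(x,r)/2$. The kernel defining $\theta_\mu(x,r)$
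is a positive superposition of characteristic functions of discs centered at $x$.
So one of these discs, $B$, satisfies $\int_B|1-b|\,d\mu>\mu(B)/2$. The centered
maximal operator of $\mu$ is of weak type $(1,1)$ with an absolute constant
\cite[Theorem 2.19]{mattila}, and therefore $\mu(H)\le Cm$. Also $\mu(E^c)\le m$,
since $\nu$ vanishes outside $E$.

By compactness, there is $r_0>0$ such that each $x\in E$ satisfies $u_\mu(x,r)>1$
for some $r>r_0$. We use the notation of Section \ref{secsym} with these $\mu$ and
$r_0$, so that $\rho>r_0$ on $E$. Let $x\in E\setminus H$ and $r_0<s<\rho(x)$. By
\eqref{rho}, there are $y$ and $r$ with $u_\mu(y,r)>1$ and $r>s+|x-y|$. Then
\eqref{harnack} and \eqref{monot} give
$$\tfrac1{64}<u_\mu(x,r)\le u_\mu(x,s)+(2C_0\ep)^2.$$
Letting $s\to\rho(x)$, we see that $u\ge1/128$ on $E\setminus H$ if $\ep$ is
small. Consequently,
$$\|\mu\|\le128\|u\|_1+Cm.$$

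On the other hand, $\theta\le2C_0\ep$ outside $H$ and $\theta\le1$ on $H$, while
$|Sb|\le2\ep+C\theta$ by Lemma \ref{stop}(a). Thus
$$\|\theta\|_2^2+\|Sb\|_2^2\le C(\ep^2\|\mu\|+m).$$
Since $m\le2\|\mu\|$, Lemma \ref{stop}(c) now yields
$\|\mu\|\le C\ep\|\mu\|+C\|\mu\|^{1/2}m^{1/2}$. Fixing $\ep$ small enough, we
obtain \eqref{claim}.

To conclude, note that $\big||\nu|-\nu\big|^2=2|\nu|(|\nu|-\re\nu)$ pointwise. By
\eqref{claim} and the Cauchy--Schwarz inequality,
$$\|\nu\|\le Cm\le C\|\sigma\|+C\|\nu\|^{1/2}\Big(\|\nu\|-\int\nu\Big)^{1/2}.$$
Hence $\|\nu\|\le C_1(\|\sigma\|+\|\nu\|-\int\nu)$ for some $C_1=C_1(n)>1$. This
says that $\int\nu\le q\|\nu\|+\|\sigma\|$ with $q=1-1/C_1$. So $A(q)\le1/\ep$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{improve}]
We may assume that $A(s)$ and $A(t)$ are finite and that $\|K*\nu\|_\infty=1$. Let
$\omega$ be the function that Lemma \ref{mean} provides for the given $\eta$. With
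$Q_j$, $\ell_j$ and $\vphi_j$ as in Lemma \ref{cover}, put
$$\nu_j=\omega_{\ell_j}*(\vphi_j\nu),\qquad\widetilde\nu=\sum_j\nu_j.$$
Then $\supp\nu_j\subset4Q_j$ and $\int\widetilde\nu=\int\nu$. Moreover,
$$K*\widetilde\nu=K*\nu+\sum_j(\omega_{\ell_j}*K-K)*(\vphi_j\nu).$$
The $j$-th term of the sum is bounded by $C_\eta$, by Lemma \ref{local}(c), and it
vanishes outside $4Q_j$, by Lemma \ref{mean}. These squares have bounded overlap,
so $\|K*\widetilde\nu\|_\infty\le C_\eta$. Applying \eqref{defA} to
$\widetilde\nu$, with parameter $s$, and using Lemma \ref{cover}, we get
\begin{equation}\label{coarse}
\Big|\int\nu\Big|\le s\|\widetilde\nu\|+C_\eta A(s)\|\sigma\|.
\end{equation}

To estimate $\|\widetilde\nu\|$ we use \eqref{defA} again. For fixed $x$, the
number $\nu_j(x)$ is the integral of the test function
$$y\longmapsto\omega_{\ell_j}(x-y)\,\vphi_j(y)\,\nu(y),$$
which is supported on $E\cap2Q_j$. The factor multiplying $\nu$ is
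$C_\eta\ell_j^{-2}$ times a bump on $B(x,\ell_j)$. So \eqref{defA}, with parameter
$t$, and Lemma \ref{local}(c) give
$$|\nu_j(x)|\le t\int|\omega_{\ell_j}(x-y)|\,\vphi_j(y)\,|\nu(y)|\,dy
+C_\eta A(t)\,\ell_j^{-2}\,\kappa(E\cap2Q_j).$$
Integrate over $x\in4Q_j$ and sum over $j$. By Lemma \ref{cover},
$$\|\widetilde\nu\|\le(1+\eta)\,t\,\|\nu\|+C_\eta A(t)\|\sigma\|.$$
Inserting this in \eqref{coarse} completes the proof.
\end{proof}

\section{Proof of Proposition \ref{lower}}\label{seclower}

Let $E$ be non-empty and let $a>\gamma_{n,+}(E)$. We begin with a duality argument
in the spirit of Davie and {\O}ksendal \cite{do}. We claim that, in the space of
real continuous functions on $E$, the convex set
$$\{\re(K*g):\ g\in\test,\ \|g\|\le a\}$$
meets the open convex set $\{f:f>1\text{ on }E\}$. Otherwise, the Hahn--Banach
theorem separates them by a non-zero real measure $\tau$ on $E$. This measure is
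positive, because it is bounded below on the second set, and we may assume that
$\|\tau\|=1$. Then
$$-\re\int g\,(K*\tau)\,dx=\re\int K*g\,d\tau\le1
\qquad\text{for }g\in\test,\ \|g\|\le a.$$
Hence $\|K*(a\tau)\|_\infty\le1$, which contradicts $a>\gamma_{n,+}(E)$.

Let $M=M(n)$ be a large constant. By the claim, there is $g\in\test$ with
$\|g\|\le Ma$ and $|K*g|>M$ on $E$. Since $K*g$ is continuous, we can fix $r_0>0$
such that $|\chi_{r_0}*K*g|>M$ on $E$. Cover $E$ by discs $B(x_j,r_0)$,
$1\le j\le J$, with distinct centers $x_j\in E$.

We add just enough mass at the points $x_j$ to make the potential large there. For
$w\in[0,r_0]^J$, put
$$\mu_w=|g|+\sum_jw_j\delta_{x_j},\qquad
F_j(w)=\sup_{r\ge r_0}u_{\mu_w}(x_j,r).$$
For $r\ge r_0$ the integrand in \eqref{defu} is at most $r_0^{-2}$, so $F_j$ is
continuous. Also $F_j(w)\ge w_j^2/r_0^2$. Consider the map of $[0,r_0]^J$ into
itself that replaces each $w_j$ by the point of $[0,r_0]$ nearest to
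$w_j+\frac1{64}-F_j(w)$. By Brouwer's theorem it has a fixed point $w$. No
coordinate $w_j$ equals $r_0$, since then $F_j(w)\ge1$ and the map would decrease
it. Therefore
$$F_j(w)\ge\tfrac1{64}\ \text{ for all }j,\qquad
F_j(w)=\tfrac1{64}\ \text{ if }w_j>0.$$
Let $\mu=\mu_w$. By \eqref{harnack}, $U_\mu\ge64^{-2}$ on $E$, and so
$\kappa(E)\le65\|\mu\|$ by \eqref{weak}.

It remains to bound the added mass. We use the notation of Section \ref{secsym}
with these $\mu$ and $r_0$, and write $g=b\mu$ with $|b|\le1$. If $w_j>0$, then
$\rho(x_j)=r_0$. Indeed, a pair $(y,r)$ with $u_\mu(y,r)>1$ and $r>r_0+|x_j-y|$
would give $F_j(w)>1/64$, by \eqref{harnack}. At these points Lemma \ref{stop}(a)
shows that $|Sb(x_j)|\ge M-C\ge M/2$, provided $M$ is large. Then, by Lemma
\ref{stop}(b),
$$\frac{M^2}4\sum_jw_j\le\|Sb\|_2^2\le C\|\mu\|,$$
with $C$ independent of $M$. For $M$ large enough this gives
$\sum_jw_j\le\|\mu\|/2$, and hence $\|\mu\|\le2\|g\|\le2Ma$. Thus
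$\kappa(E)\le130Ma$, and we let $a$ decrease to $\gamma_{n,+}(E)$. \qed

\section{Some remarks}\label{secremarks}

\subsection{Other kernels}
Apart from being odd, homogeneous of degree $-1$ and smooth away from the origin,
the kernel entered the argument only through Lemmas \ref{mean}, \ref{perm} and
\ref{fourier}. Their proofs also apply to
$x_1^{2n-1}/|x|^{2n}-ix_2^{2m-1}/|x|^{2m}$, for any $n,m\ge1$. So we recover the
comparability of $\gamma$ with the mixed capacities $\gamma_{n,m}$ of
\cite{cmpt2}. The second theorem of that paper, on $d-1$ components of $x/|x|^2$
in $\mathbb R^d$, is a separate result and is not treated here.

\subsection{The constant}
The constant in Theorem \ref{main} must depend on $n$. If $T$ is the
characteristic function of $B(0,1)$, then
$\|K_i*T\|_\infty\le2\int_{-\pi}^{\pi}|\cos t|^{2n-1}dt$, which tends to $0$ as
$n\to\infty$. Hence $\gamma_n(B(0,1))\to\infty$.

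\begin{thebibliography}{CMPT2}

\bibitem[CMPT1]{cmpt1} V. Chousionis, J. Mateu, L. Prat and X. Tolsa,
\emph{Calder\'on-Zygmund kernels and rectifiability in the plane},
Adv. Math. 231 (2012), 535--568.

\bibitem[CMPT2]{cmpt2} V. Chousionis, J. Mateu, L. Prat and X. Tolsa,
\emph{Capacities associated with Calder\'on-Zygmund kernels}, arXiv:1112.3849.

\bibitem[CP]{cp} V. Chousionis and L. Prat, \emph{Some Calder\'on-Zygmund kernels
and their relations to Wolff capacities and rectifiability}, arXiv:1401.6863.

\bibitem[D\O]{do} A. M. Davie and B. {\O}ksendal, \emph{Analytic capacity and
differentiability properties of finely harmonic functions},
Acta Math. 149 (1982), 127--152.

\bibitem[F]{fv} M. Fern\`andez-Vilaseca, \emph{A $Tb$ type theorem for suppressed
kernels}, arXiv:2606.26401.

\bibitem[MPV]{mpv} J. Mateu, L. Prat and J. Verdera, \emph{Capacities associated
with scalar signed Riesz kernels, and analytic capacity}, arXiv:1004.2170.

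\bibitem[MTV]{mtv} J. Mateu, X. Tolsa and J. Verdera, \emph{The planar Cantor sets
of zero analytic capacity and the local $T(b)$-theorem},
J. Amer. Math. Soc. 16 (2003), 19--28.

\bibitem[Ma]{mattila} P. Mattila, \emph{Geometry of sets and measures in Euclidean
spaces}, Cambridge University Press, 1995.

\bibitem[Me]{me} M. S. Melnikov, \emph{Analytic capacity: a discrete approach and
the curvature of measure}, Sb. Math. 186 (1995), 827--846.

\bibitem[MV]{mv} M. S. Melnikov and J. Verdera, \emph{A geometric proof of the
$L^2$ boundedness of the Cauchy integral on Lipschitz graphs},
Internat. Math. Res. Notices (1995), 325--331.

\bibitem[NTV]{ntv} F. Nazarov, S. Treil and A. Volberg, \emph{The $Tb$-theorem on
non-homogeneous spaces that proves a conjecture of Vitushkin},
preprint (2002), arXiv:1401.2479.

\bibitem[S]{sarkar} A. D. Sarkar, \emph{Subadditivity of analytic capacity},
arXiv:2612.12389.

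\bibitem[T1]{indiana} X. Tolsa, \emph{On the analytic capacity $\gamma_+$},
Indiana Univ. Math. J. 51 (2002), 317--343.

\bibitem[T2]{semiad} X. Tolsa, \emph{Painlev\'e's problem and the semiadditivity
of analytic capacity}, Acta Math. 190 (2003), 105--149.

\bibitem[Ve]{verdera} J. Verdera, \emph{On the $T(1)$-theorem for the Cauchy
integral}, Ark. Mat. 38 (2000), 183--199.

\bibitem[Vi]{vi} A. G. Vitushkin, \emph{The analytic capacity of sets in problems
of approximation theory}, Russian Math. Surveys 22 (1967), 139--200.

\end{thebibliography}
\end{document}
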